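\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{set}[thm]{Setting}
\newtheorem{nota}[thm]{Notation}
\newtheorem{cons}[thm]{Construction}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\title[Fano deformation rigidity]{Fano deformation rigidity of rational homogeneous spaces of arbitrary Picard number}
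\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all rational homogeneous spaces that are rigid under Fano deformation. For a simple group the exceptions are the point--line flag varieties of odd-dimensional projective spaces, the flag varieties of type $D$ of Picard number at least two with exactly one marked spin node, and three spaces of type $B_3$. In particular, every flag variety of an exceptional group is rigid. The case of submaximal Picard number completes and corrects a theorem of Q.~Li. The proof combines symbol algebras with topological restrictions on the fibers of the Mori contractions of a smooth degeneration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are complex. A Fano manifold $S$ is \emph{rigid under Fano deformation} if, whenever it occurs in a smooth connected family of Fano manifolds, all members of the family are isomorphic to it. A member not isomorphic to $S$ is a \emph{Fano degeneration} of $S$.

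Let $G$ be a simply connected simple group with set of simple roots $R$, numbered as in Bourbaki. A subset $I\subset R$ of marked nodes defines a space $G/P_I$ of Picard number $|I|$. The case $|I|=1$ is due to Hwang and Mok. The exception was found by Pasquier and Perrin, and its degenerations were determined by Hwang and Li.

\begin{thm}[\cite{Hw97,HM98,HM02,HM05,PP10,HL22}]\label{t.HM}
A rational homogeneous space of Picard number one other than $B_3/P_{\al_2}$ is rigid under Fano deformation. The only Fano degeneration of $B_3/P_{\al_2}$ is the $G_2$-horospherical sevenfold. Its lines through a general point form the scroll $\PP(\cO(-1)\oplus\cO(-3))$.
\end{thm}

In higher Picard number, rigidity was proved by Wi\'sniewski for point--hyperplane flags \cite{Wi91} and by Weber and Wi\'sniewski for complete flags \cite{WW17}. Li treated $|I|=\operatorname{rank}G-1$ and some further families in type $ADE$ \cite{Li18b}. He also showed that a product is rigid if and only if its factors are \cite{Li18a}, so it suffices to consider simple groups. The general classification is recorded as an open problem in \cite{FL20}. Our main result solves it.

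\begin{thm}\label{t.main}
The space $G/P_I$ fails to be rigid under Fano deformation if and only if, up to an automorphism of the Dynkin diagram, one of the following holds:
\begin{enumerate}
\item $G=A_{2m-1}$, $m\geq2$, and $I=\{\al_1,\al_2\}$;
\item $G=D_n$, $n\geq4$, $|I|\geq2$, $\al_n\in I$ and $\al_{n-1}\notin I$;
\item $G=B_3$ and $I$ is $\{\al_2\}$, $\{\al_1,\al_3\}$ or $\{\al_2,\al_3\}$.
\end{enumerate}
\end{thm}

\begin{cor}
The space $G/P_{R\setminus\{\delta\}}$ is rigid under Fano deformation unless, up to symmetry, $(G,\delta)$ is $(A_3,\al_3)$, $(B_3,\al_1)$, $(B_3,\al_2)$ or $(D_n,\al_{n-1})$ with $n\geq4$. In these cases it is not rigid.
\end{cor}

Thus the variety of flags of lines and planes on $Q^6$, left undecided in \cite{Li18b}, is not rigid. The spaces of type $D_n$ with $n\geq5$ must be added to the exceptions in \cite[Theorem 1.4]{Li18b}. The argument for $D_5$ given there misses the pair $\{\al_3,\al_5\}$ when $\al_4$ is unmarked.

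The degenerations are as follows.

\begin{cons}\label{c.split}
Let $(M,E)$ be $(\PP^{2m-1},T(-2))$, or $D_n/P_{\al_n}$ with its tautological bundle, or $Q^5$ with its spinor bundle. A symplectic form, a non-isotropic vector or a non-isotropic spinor, respectively, gives an exact sequence $0\to E'\to E\to\cO\to0$. Let the extension class tend to zero, and take the associated flag bundles.
\end{cons}

\begin{cons}\label{c.horo}
Embed $B_3/P_{\al_2}$ in $\Gr(2,8)$ by the spin representation. Under $G_2$ this representation is $\C e\oplus\C^7$. Degenerate $B_3/P_{\al_2}$ by rescaling $e$, and take the projectivized tautological bundle.
\end{cons}

The first case of Construction \ref{c.split} appears in \cite{HM05,WW17}. The three sections used there are the nestings of \cite{MOS20}. The base of Construction \ref{c.horo} is the degeneration of \cite{PP10}; see also \cite{Ku23} and \cite[\S3.5]{Ma25}.

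To prove rigidity we use, as in \cite{HM02,Li18b}, Serre's presentation of the symbol algebra at a general point. This reduces the problem to pairs of marked roots, but it does not decide those pairs. The additional input is topological. In a smooth degeneration, a fiber of a Mori contraction can exceed the expected dimension by $d$ only in codimension at least $d$, and it cannot contain certain linear spaces. We show that a degenerate symbol algebra produces fibers violating these restrictions, except in the cases of Theorem \ref{t.main}.

Section \ref{s.hom} fixes notation and proves two lemmas of linear algebra. Section \ref{s.def} contains the topological restrictions and the criteria for rigidity. In Section \ref{s.rig} we check the constructions, treat Picard number two, and deduce the general case.

\section{Geometry on rational homogeneous spaces}\label{s.hom}

\subsection{Distributions, lines and quadrics}

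\begin{nota}
Put $S=G/P_I$ and $J=R\setminus I$. For $A\subset I$ let $p_A:S\to G/P_A$ be the projection. The fibers of $p_{I\setminus A}$ are the \emph{$A$-fibers}. They are isomorphic to a homogeneous space $S^A$. Its Dynkin diagram, \emph{the diagram of $A$}, consists of the components of $J\cup A$ that meet $A$. A pair is \emph{$J$-connected} if its diagram is connected.

For $\al\in I$ let $L_\al$ be the fundamental line bundle. An \emph{$\al$-line} is a line in an $\al$-fiber. Let $T^\al$ be the tangent bundle along the $\al$-fibers and $D^\al\subset T^\al$ the minimal invariant distribution. The latter is a tensor product of irreducible representations of the components of $J$ adjacent to $\al$. A class in $H^{2i}$ has \emph{degree} $i$. A bundle on $\PP^1$ is \emph{balanced} if its summands have equal degrees.
\end{nota}

Let $\g=\bigoplus\g_i$ be the grading defined by $I$. The algebra $\g_-$ is generated by $\g_{-1}$. Its relations are the $\g_0$-modules generated by
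\begin{equation}\label{e.serre}
(\operatorname{ad}e_\al)^{1-\langle\delta,\al^\vee\rangle}e_\delta,\qquad \al\in I,\quad\delta\in R\setminus\{\al\};
\end{equation}
see \cite{Ko61} or \cite[\S2.2]{Li18b}. Each relation involves at most two marked roots.

A \emph{quadric} of $G/P_\al$ is a translate of the subvariety given by a subdiagram $(B_m,\al_1)$, $m\geq2$, or $(D_m,\al_1)$, $m\geq3$. In a Segre product we take the quadrics of the factors and the products of two lines. In a Veronese surface we take the conics.

\subsection{Lattices and subspaces}

Let $K$ be an algebraically closed valued field with valuation ring $O$ and residue field $\C$. We write ``mod $t$'' for reduction modulo the maximal ideal. A lattice in a representation $V_K$ of a reductive group $H$ is \emph{standard} if it is a translate of $V\otimes O$ by $H(K)\times K^*$.

By the Cartan decomposition, two standard lattices $U,U'$ differ by a cocharacter. The limit map of this cocharacter sends a general point of a flag variety of $U'$ to its reduction with respect to $U$. Its image is an extreme fixed component, which we call the \emph{sink of $U'$ in $U$}.

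\begin{lem}\label{l.local}
Let $Z\subset\PP(V)$ be a Segre product of minimally embedded cominuscule varieties, or the Veronese surface. If the norm of a lattice in $V_K$ agrees with a standard norm on the cone over each quadric of $Z_K$, then it agrees with a standard norm on the cone over $Z_K$.
\end{lem}

\begin{proof}
For projective spaces and quadrics there is nothing to prove. For a product, the hypothesis on products of lines gives $\|a\otimes b\|=\|a\|\,\|b\|$. For the Veronese surface it says that $u\mapsto\|u^2\|^{1/2}$ is a norm.

In the remaining cases fix $z\in Z(K)$, with affine tangent space $\widehat T$. The quotient norm on $\widehat T/z$ satisfies the hypothesis for the variety of lines through $z$. By induction it is standard on that variety. A splitting of the lattice in $\widehat T$ is induced by a point opposite to $z$. Hence some standard norm agrees with the given one on all lines through $z$.

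A standard norm on a quadric is determined by its values on a tangent hyperplane section. So the two norms agree on all quadrics through $z$. These quadrics contain every point joined to $z$ by two lines. We may therefore replace $z$ by any collinear point and repeat.
\end{proof}

\begin{lem}\label{l.ratio}
Let $H$ be simple, $V$ irreducible, $0\neq D\subsetneq V$ a subspace, and $W\subset A\otimes V$, where $H$ acts trivially on $A$. For general $g\in H$,
\[\dim\big(W\cap(A\otimes gD)\big)\leq\frac{\dim D}{\dim V}\dim W,\]
with equality only if $W=A_0\otimes V$.
\end{lem}

\begin{proof}
For $g$ in a compact form, the left side is at most the trace of the product of the orthogonal projections onto $W$ and $A\otimes gD$. The average of this trace is the right side. Equality forces these projections to commute. The projections onto the $gD$ generate $\operatorname{End}V$, because $V$ is not a tensor product of nontrivial representations.
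\end{proof}

\section{Fano deformation of rational homogeneous spaces}\label{s.def}

\subsection{Limits and minimal rational curves}

Since $H^1(S,TS)=0$, a degeneration of $S$ lies in the closure of an orbit in a Hilbert scheme. So it suffices to consider the following situation.

\begin{set}
Let $\pi:\cX\to\Delta$ be a smooth family of Fano manifolds over a germ of algebraic curve with parameter $t$. We identify it with $S\times\Delta^*$ for $t\neq0$, and put $X=\cX_0$. Let $K$ be the algebraic closure of the function field, with a valuation extending $\operatorname{ord}_t$. Finite base changes are made without mention.
\end{set}

The \emph{limit} of a subvariety defined over $K$ is the special fiber of its closure. The \emph{normalized limit} is the special fiber of the normalized closure, after a base change that makes it reduced. A $K$-point is \emph{general} if its limit is. We have $H^*(X)=H^*(S)$, and homogeneous bundles extend to $\cX$ as topological bundles. We also use $T^\al$ and $D^\al$ for the saturated extensions of these distributions. The following facts will be used throughout.

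\smallskip
\noindent(F1) The nef cone is constant in the family \cite{Wi09}. So $p_A$ extends to a contraction $f_A:\cX\to\cY_A$ with normal special fiber $Y_A$, and $\cX\to\prod_\al\cY_\al$ is finite.

\smallskip
\noindent(F2) A rational function on $X$ that is constant on the general $\al$-fibers for all $\al$ is constant, since its polar divisor has degree zero on all extremal rays. Hence the $T^\al$ generate $TX$ under brackets at a general point; compare \cite[\S3]{Li18b}.

\smallskip
\noindent(F3) By semicontinuity of $h^0$ and the classification of varieties of $\Delta$-genus zero \cite{Fu90}, the normalized limit of a linear subspace is a projective space, and that of a quadric is a quadric of rank at least two. In particular, a linear subspace over $K$ carries a lattice, unique up to a scalar. A normalized equidimensional family of limits of linear spaces over a normal base is a projective bundle \cite{AD14}.

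\smallskip
\noindent(F4) Rational curves of degree one through a general point $y$ of a polarized projective variety are immersed at $y$, and their tangent map to $\PP(T_y)$ is finite \cite[Theorems 3.3, 3.4]{Ke02}. So for a general $K$-point $y$ of $\cY_\al$, the tangent lattice $\Lambda_y$ induces on each linear subspace through $y$ the tangent lattice given by (F3).

\smallskip
\noindent(F5) Let $(F,L)$ be a normal polarized $n$-fold with a covering family of rational curves of degree one. Let $p$ be the dimension of the subfamily through a general point. If $p\geq n-1$, then $F\cong\PP^n$. If $p\geq n-2$ and general chains connect $F$, then $F$ is $\PP^n$ or a quadric. Indeed, on a resolution $h^0(K_F+jL)=0$ for $j<p+2$, and in the second case $h^0(K_F+nL)\leq1$ and $\chi(\cO)=1$. These are Fujita's characterizations \cite[\S2]{Fu89}.

\smallskip
We call $\cY_A$ \emph{standard} if its trivialization over $\Delta^*$, modified by an element of $G(K)$, extends over $\Delta$. We say that \emph{the $A$-fibers are standard} if the same holds for the family of $A$-fibers through a general $K$-point and the group of the diagram of $A$. By Theorem \ref{t.HM} the $\al$-fibers are standard, except possibly for $B_3/P_{\al_2}$, $B_m/P_{\al_m}$ and $C_m/P_{\al_1}$. In the last two cases they are standard for their full automorphism group. Standard $\al$-fibers define a standard lattice for each component of $J$ adjacent to $\al$.

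\subsection{Fibers of the contractions}

Fix $A\subset I$. Write $f:X\to Y_A$ for the contraction and $\varphi$ for the dimension of its general fiber. A fiber of larger dimension is \emph{fat}. A \emph{base class} of $f$ is a class pulled back from $G/P_A$. The next lemma extends the equidimensionality results of \cite{WW17}.

\begin{lem}\label{l.fat}
\begin{enumerate}
\item Let $T\subset Y_A$ be closed, with $\dim f^{-1}(T)=\varphi+d$. Base classes of degree greater than $d$ vanish on $f^{-1}(T)$. The class of any component of dimension $\varphi+d$ is pulled back from $G/P_A$.
\item If $\cY_A\to\Delta$ is smooth, there are no fat fibers.
\item If $B\subset X$ is irreducible of codimension $c$ and $f(B)$ has codimension $\kappa$, then $\kappa\leq2c$. The whole fiber through a general point of $B$ has dimension at most $\varphi+\kappa/2$.
\item The fat fibers, and the preimage of any subset of codimension two, have codimension at least two in $X$.
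\item If the general fiber is $S^{I\setminus A}$, then $f_A$ is a fiber bundle outside a subset of codimension two in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Psi$ be the complex of nearby cycles of $\Q$ on $Y_A$. Since $\pi$ is smooth, proper base change and Leray--Hirsch give
\[H^*(f^{-1}T)=H^*(T,\Psi)\otimes H^*(S^{I\setminus A}),\]
and base classes lie in the first factor. This proves (1) and (2). As $\Psi[\dim Y_A]$ is perverse, $H^i(\Psi)$ vanishes at a general point of $f(B)$ for $i>\kappa$. So the fiber there has dimension at most $\varphi+\kappa/2$. It also has dimension at least $\varphi+\kappa-c$, which gives (3).

If $c=1$ and $\kappa=2$, a general fiber of $B$ is the pullback of a class in $H_2(G/P_A)$ killed by all $L_\al$, $\al\in A$. Such a class is zero. This proves (4).

By (4), after removing a subset of codimension two in $Y_A$, the base $\cY_A$ is smooth and $f_A$ is flat. The locus where the fiber is $S^{I\setminus A}$ is the quotient of a relatively affine Isom scheme by a reductive group. So its complement in $\cY_A$ is a divisor. This complement is a proper subset of $Y_A$, hence empty.
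\end{proof}

\begin{lem}\label{l.linear}
Let $\PP^r\subset S_K$, $r\geq2$, be a linear subspace on which a homogeneous bundle $E$ of rank $r$ restricts to $T(-1)$. Its normalized limit $\PP^r\to X$ does not extend to a morphism $\PP^{r+1}\to X$.
\end{lem}

\begin{proof}
The class $E+\cO(-1)-(r+1)$ in the topological $K$-group of $\PP^{r+1}$ would vanish on $\PP^r$. By Bott periodicity its top Chern class would be divisible by $r!$. But its total Chern class is $1-h^{r+1}$, where $h$ is the hyperplane class.
\end{proof}

\begin{lem}\label{l.quadric}
An even-dimensional quadric in an $\al$-fiber over $K$ has smooth normalized limit.
\end{lem}

\begin{proof}
Its two rulings have independent Schubert classes. A singular quadric of dimension $2j$ has $H_{2j}$ of rank one.
\end{proof}

The limit of the variety of $\be$-lines is equidimensional. Its \emph{main} component consists of the lines in general $\be$-fibers and their limits. Any other component is \emph{extra}. If an extra component sweeps out $B$ of codimension $c$, then its lines through a general point of $B$ depend on $c$ more parameters than the lines through a point of $S^\be$.

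\begin{lem}\label{l.proj}
Suppose $S^\be=\PP^r$, and let $f=f_{I\setminus\{\be\}}$.
\begin{enumerate}
\item Outside the fat fibers, $f$ is a $\PP^r$-bundle over a smooth base. Each point of a fat fiber lies on infinitely many limits of fibers. If $r=1$, a fat fiber yields an extra component.
\item Suppose that an extra component sweeps out $B$ of codimension $c$. Then $r=1$ and $c$ is even. The general fiber $F$ of $B$ has normalization $\PP^{c+1}$, on which base classes of odd degree vanish.
\item If $r=2$, the fat fibers have codimension at least three.
\end{enumerate}
\end{lem}

Here and below, a general fiber of $B$ means an irreducible component of it.

\begin{proof}
(1) Let $\cX'\to\cY'$ be the normalized family of fibers and their limits. It is a $\PP^r$-bundle by (F3). The target $\cY$ of an elementary contraction of fiber type is factorial, so the exceptional locus of $\cY'\to\cY$ is a divisor. Its preimage is exceptional over $\cX$, because $X$ is irreducible. Elsewhere $\cX'=\cX$.

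(2) The lines through a general point give $\dim F\geq r+c$, and Lemma \ref{l.fat} gives equality. By (F5), $F$ has normalization $\PP^{r+c}$. So $r=1$ by Lemma \ref{l.linear}. Now $L_\be^2$ agrees on $F$ with a base class, and base classes of degree $c+1$ vanish on $F$. The other assertions follow.

(3) A general point of a component of codimension two lies on a two-dimensional family of limit planes, by purity of the exceptional locus of $\cX'\to\cX$. By (2), the lines through the point in these planes form a surface. This surface carries a two-dimensional family of curves of degree one, so its normalization is $\PP^2$ by (F5). The cone over it contradicts Lemma \ref{l.linear}.
\end{proof}

\begin{lem}\label{l.jump}
Let $I=\{\al,\be\}$ consist of adjacent roots.
\begin{enumerate}
\item If $T^\al$ has a nonzero section on a general $\be$-line, then there is an extra component of $\be$-lines.
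\item On a surface $\PP^1\times\PP^1\to X$ ruled by $\al$-lines and $\be$-lines, some base class of degree two of $f_\al$ or $f_\be$ is nonzero. In particular, the surface meets a fat fiber.
\end{enumerate}
\end{lem}

\begin{proof}
The map from $\be$-lines $C$ to lines of $\cY_\be$ has differential with kernel $H^0(C,T^\al)$. This kernel is zero on $S$. If the main component is contracted, another component must cover the limit of the image. For (2), the class $L_\al L_\be$ is a linear combination of $L_\al^2$, $L_\be^2$ and the quadratic invariants of the Levi factors of $P_\al$ and $P_\be$. Apply Lemma \ref{l.fat}(1).
\end{proof}

\subsection{Symbol algebras and reduction to homogeneous submanifolds}

Let $\cT$ be the relative tangent module of $\cY_A$ at the generic point of $Y_A$. For a submodule $\cD$, let $\cD^k$ be generated by the brackets of length at most $k$. The next two results adapt \cite{HM02} and \cite[\S3]{Li18b}.

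\begin{prop}\label{p.serre}
Suppose that $G/P_A$ is not a projective space and that its Lie algebra of vector fields is $\g$. Let $\cD\subset\cT$ be a standard lattice in the distribution $\g_{-1}$, preserved by the vector fields of $\cY_A/\Delta$ and bracket generating mod $t$. If each relation \eqref{e.serre} of degree $k$ takes values in $\cD^{k-1}$, then $\cY_A$ is standard.
\end{prop}

\begin{proof}
The module $\bigoplus\cD^k/\cD^{k-1}$ is a quotient of the free module on $\g_-$, and it has the same rank. So it is free. By Nakayama's lemma the $\cD^k$ exhaust $\cT$. Thus the symbol algebra at a general point of $Y_A$ is $\g_-$.

The vector fields of $\cY_A/\Delta$ restrict to a Lie algebra of dimension $\dim\g$ on $Y_A$, which preserves the $G_0$-structure. Its associated graded algebra embeds in the prolongation of $(\g_-,\g_0)$, which is $\g$ by \cite[Theorem 5.2]{Ya93}. So it is isomorphic to $\g$ and has an open orbit with parabolic isotropy. This orbit is compact, so $Y_A\cong G/P_A$ and the family is trivial.
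\end{proof}

\begin{cor}\label{c.crit}
The family $\cX$ is standard in each of the following cases.
\begin{enumerate}
\item $I=\{\al,\be\}$ is not adjacent, both kinds of fibers are standard, and they define the same lattice for the component of $J$ between $\al$ and $\be$.
\item $I=\{\al,\be\}$ is adjacent, both kinds of fibers are standard, $D^\al$ is balanced on general $\be$-lines, and $D^\be$ is balanced on general $\al$-lines.
\item $|I|\geq3$ and the fibers of every $J$-connected pair are standard.
\end{enumerate}
\end{cor}

\begin{proof}
In each case $\cD=\bigoplus D^\al$ is standard. It is saturated by (F1) and bracket generating by (F2). Quadratic relations hold by saturation, and relations supported in a standard fiber hold in that fiber. This proves (1) and (3).

In (2), $D^\al$ is, for $t\neq0$, a twist of a trivial bundle along the $\be$-fibers. Balancedness says that its lattice is constant along general lines, hence along the fiber. So the map $x\mapsto D^\al_x\subset\Lambda_y$ is equivariant on the fiber. For suitable integral vector fields, the mixed relation that is linear in $D^\al$ therefore takes values in $T^\be$. There it lies in the lower step of the filtration, because the $\be$-fibers are standard. The other mixed relation is symmetric.
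\end{proof}

We will use the following observation. Suppose that the integral tangent vectors of a linear subspace $P$ through a general $K$-point all lie in $\cD$ near that point. Then
\begin{equation}\label{e.plane}
[u,v]\in\cD\quad\text{at that point, if }u,v\in\cD\text{ are tangent to }P\text{ there.}
\end{equation}
Indeed, a $1$-form that is integral on $\cD$ is regular on the closure of $P$, and so is its differential.

\begin{prop}\label{p.quadrics}
Let $\be\in I$ be a long root with only simple edges, such that $G/P_\be$ is not a projective space and the $\be$-fibers are standard. Suppose that, for general $K$-points $y$, the norm of $\Lambda_y$ is standard on the directions of lines. Then $\cY_\be$ is standard. This hypothesis holds if all quadrics through $y$ have smooth normalized limits.
\end{prop}

\begin{proof}
Let $\cD$ be generated by the integral tangent vectors to lines. It is standard and contains the images of $D^\be$, so it is bracket generating by (F2). The relations are generated by tangent spaces of planes, and hold by \eqref{e.plane}. The last assertion follows from (F4) and Lemma \ref{l.local}.
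\end{proof}

\begin{lem}\label{l.compare}
Suppose that $\cY_{I\setminus\{\al\}}$ is standard and $\cX$ is not. Let $B\subset X$ be the image of the special fiber under the resulting rational map $S\times\Delta\dashrightarrow\cX$. Put $c=\operatorname{codim}B$ and $\kappa=\operatorname{codim}f_\al(B)$. Then
\[2\leq c<\kappa\leq2c,\]
so $f_\al$ has fat fibers along $B$. Moreover, there is an integrable distribution $\cW$ of rank $\kappa$ on an open subset of $G/P_\al$ whose graded pieces satisfy
\begin{equation}\label{e.ratio}
c\leq\sum\nolimits_i\rho_i\dim\cW_i .
\end{equation}
Here $\rho_i$ is the rank of the $i$-th graded piece of $T^\al$ divided by that of $T(G/P_\al)$.
\end{lem}

\begin{proof}
The fibers of $S\dashrightarrow B$ define a distribution $\cK\subset T^\al$ of rank $c$. If $c=0$, the two polarized families are isomorphic in codimension one, hence isomorphic. So $c>0$. Let $\cW$ be tangent to the fibers of the induced map $G/P_\al\dashrightarrow Y_\al$. Then $\cW_y$ contains $\cK_x$ for general $x\in p_\al^{-1}(y)$. The subspaces $T^\al_x$ have zero intersection, so $\kappa>c$. Apply Lemma \ref{l.fat}, and apply Lemma \ref{l.ratio} to each graded piece.
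\end{proof}

On a general $\al$-fiber, the map $S\dashrightarrow B$ is the limit map onto a sink.

\section{Rigidity and degeneration under Fano deformation}\label{s.rig}

\subsection{The degenerations}

\begin{prop}\label{p.examples}
The spaces listed in Theorem \ref{t.main} are not rigid.
\end{prop}

\begin{proof}
In Construction \ref{c.split} the dual of $E'\oplus\cO$ is globally generated. So on the special fiber the $L_\al$ are globally generated and together define a finite map. The anticanonical class is a positive combination of them, hence ample. Scaling $\cO$ gives a nontrivial $\C^*$-action that is trivial on $M$. The homogeneous space has no such action, since its automorphism algebra is simple. This covers (1), (2) and $(B_3,\{\al_1,\al_3\})$.

In Construction \ref{c.horo} the flat limit contains the planes $\langle u,v+e\rangle$, where $\langle u,v\rangle\subset\C^7$ runs over the closed $G_2$-orbit. Their closure is the horospherical variety \cite[\S3.5]{Ma25}. It has the Hilbert polynomial of $B_3/P_{\al_2}$ by \cite{PP10}, so it is the flat limit. The $\PP^1$-bundle over it lies in $\Gr(2,8)\times\PP^7$ and is Fano as before. It is not homogeneous, because its base is not.
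\end{proof}

\subsection{Two non-adjacent roots}

Let $I=\{\al,\be\}$, and let $J_0$ be the component of $J$ between them. When $J_0=A_{r-1}$, let $E$ be its standard representation, and $E^\al,E^\be$ the lattices defined by the two kinds of fibers.

\begin{prop}\label{p.far}
Suppose that $\cX$ is not standard. After naming the roots suitably, there is a subvariety $B\subset X$ of codimension $c$ whose general fiber under $f_\al$ has dimension $\dim S^\be+c$, and one of the following holds.
\begin{enumerate}
\item $(G,\al,\be)=(D_n,\al_k,\al_n)$ and $c=n-k\geq3$. If $c\geq4$, then $\cY_\be$ is standard and the sink of $E^\be$ in $E^\al$ is a point. If also $k\geq2$, then $E^\be=E^\al+Ot^{-m}e$ up to a scalar, for some vector $e$.
\item $(G,\al,\be)=(B_3,\al_3,\al_1)$, $c=3$, and the $\al$-fibers are not standard.
\end{enumerate}
In (2), and in (1) with $k=1$ and $c\geq4$, the variety $B$ meets a general $\al$-fiber in one point, and $f_\al(B)$ is a point.
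\end{prop}

The proof occupies this subsection. The roots are named afresh in each case.

\subsubsection{$J_0$ is the path between the roots}

Assume that the diagram of $\al$ has type $A$, that $J_0$ is the path between $\al$ and $\be$, and that its last root $\delta$ satisfies $\langle\delta,\be^\vee\rangle=-1$. This covers types $A$ and $C$, type $B_n$ with $\al_n\notin I$, the pair $(F_4,\al_4,\al_2)$, and the pairs in types $D$ and $E$ not separated by the branch node.

Write $D^\al=A\otimes E$. For $a\in A$, the space $a\otimes E$ is tangent to a linear $\PP^r$. Along a $\be$-line $C$ tangent to $D^\be$, these spaces form a pencil of hyperplanes in a $\PP^{r+1}\subset G/P_\al$. The base of the pencil has tangent space $a\otimes H(C)$ for a hyperplane $H(C)\subset E$. The map $C\mapsto H(C)$ is the projection of the variety of such lines through a point onto its $J_0$-factor.

Let $C$ pass through a general $K$-point. By (F3) the pencil gets one lattice from $C$ and one from $\PP^{r+1}$. If they differed, a general member of the pencil would reduce to a single point of the limit of $C$. The limit of $\PP^{r+1}$ would then lift to $X$, contradicting Lemma \ref{l.linear}. So they agree. By (F4),
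\begin{equation}\label{e.pencil}
\text{the derivative of $a\otimes E$ along $C$ is nonzero mod $t$, with kernel $H(C)$.}
\end{equation}
The lattice of $A$ is constant along $C$, because $A\otimes H(C)$ is. So this derivative is tensorial, and $H(C)$ mod $t$ depends only on the direction of $C$ mod $t$. In other words, $C\mapsto H(C)$ extends to a morphism on the special fiber. If the $\be$-fibers are standard, this says that $E^\al=E^\be$, and Corollary \ref{c.crit} applies.

Otherwise the general $\be$-fiber is horospherical. In type $B$ the morphism would fiber the scroll of Theorem \ref{t.HM} in conics, which is impossible.

In type $F_4$, the lines through $y\in G/P_{\al_2}$ form $\PP^{2*}\times\PP^1$, where $\PP^2$ is the $\al$-fiber. They define a saturated subsheaf of rank two of $T_yY_\be\otimes\cO$ on $\PP^{2*}$, with generic splitting $\cO(-1)\oplus\cO(-3)$. By the Grauert--M\"ulich theorem it contains $\cO(-1)$. This gives a linear map $\C^3\to T_yY_\be$. By Chevalley's formula,
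\begin{equation}\label{e.even}
L_{\al_2}^3\ \text{is divisible by $2$ in }H^*(F_4/P_{\al_2},\Z).
\end{equation}
If the linear map is injective, the corresponding $\be$-lines meeting a general line of $\PP^2$ sweep out a threefold with $L_{\al_2}^3=1$, contradicting \eqref{e.even}. If not, one line of $Y_\be$ lifts through all general points of $\PP^2$, by (F4). This contradicts \eqref{e.pencil}.

\subsubsection{Roots separated by the branch node, not both adjacent to it}

Suppose that $\al$ is not adjacent to the branch node. The diagram of a quadric of $G/P_\be$ then avoids $\al$, so the quadric lifts to a $\be$-fiber. By Lemma \ref{l.quadric} and Proposition \ref{p.quadrics}, $\cY_\be$ is standard. If $\be$ is not adjacent to the branch node either, then $\cY_\al$ is standard too. In that case $\cX$ is standard by Lemmas \ref{l.compare} and \ref{l.fat}(2).

If $\be$ is adjacent to it, then $S^\al$ is a Grassmannian and $\rho_i=0$ for $i\geq2$. In type $E$, the ratio $\rho_1$ is at most $m/2^{m-1}$, $6/27$ or $7/56$, according as the diagram of $\be$ is $D_m$ $(m\geq5)$, $E_6$ or $E_7$. So $\rho_1<\frac12$, and $\cX$ is standard by \eqref{e.ratio}.

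For $(D_n,\al_k,\al_n)$ we have $\rho_1=\frac12$. If $\cX$ is not standard, then $\kappa=2c$, and Lemma \ref{l.ratio} gives $\cW=A_0\otimes\C^{2(n-k)}$. Integrability forces $\dim A_0=1$. So $\cK=A_0\otimes E$ and $c=n-k$. The cocharacter acting on $\Gr(k,n)$ therefore has a simple top weight, and its other weights are equal if $k\geq2$. This gives (1) for $c\geq4$.

\subsubsection{Both roots adjacent to the branch node}

Here $D^\al=A\otimes E$ and $D^\be=W\otimes E$, with $r\geq3$. Suppose $E^\al\neq E^\be$. Fix a general $K$-point $x$, general vectors of $A$ and $W$, a general $u_1\in E^\be$, and general $u_2,u_3,\ldots\in E^\al$.

\smallskip
\emph{Step 1.} The plane $\langle u_1,u_2\rangle$ determines a flag variety $\Phi\subset\PP^3\times\PP^3$ of type $A_3$ through $x$. Since the two lattices differ on this plane, the limit of $\Phi$ is given by a degenerate bilinear form. So it contains $P_\be=\{pt\}\times\PP^3$ in a $\be$-fiber and $P_\al=\PP^3\times\{pt\}$ in an $\al$-fiber.

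The class $P_\al+P_\be$ comes from $H_6(\Phi)$. For the form $x_0y_0+x_1y_1+x_2y_2+tx_3y_3$, it is the alternating sum of the limits of
\[\{x_0=x_1=0\},\qquad\{x_0=y_2=0\},\qquad\{y_1=y_2=0\}.\]
Forms of lower rank are specializations of this one.

We claim that a base class of degree three of $f_\al$ is nonzero on $P_\be$, or symmetrically. Suppose not. Correct $\ch_3A$, $\ch_3W$ and $\ch_3E$ by polynomials in $L_\al,L_\be$ so that they vanish on $\Phi$, and hence on $P_\al+P_\be$. The first two are base classes of $f_\al$ and $f_\be$, so they vanish on $P_\al$ and $P_\be$ separately. Hence $P_\al$ and $P_\be$ have the classes of linear spaces in the fibers on which $E$, suitably twisted, is $T(-1)$ plus a trivial bundle. So $\ch_3E=\frac16$ on both. But on $\Phi$ we have
\[E=\cO(1,0)\otimes\big(4-\cO(1,0)-\cO(0,-1)\big)+(r-2),\]
and the resulting polynomial takes the values $-\frac56$ and $\frac16$. This is a contradiction.

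So we may assume that a base class $e$ of $f_\al$ of degree three is nonzero on $P_\be$.

\smallskip
\emph{Step 2.} Let $\PP(U)=\PP^r$ be the linear space through $x$ in the $\al$-fiber, so that $U/x=E^\al$. The $\be$-lines meeting it project onto the family $\PP(W)\times\Gr(2,U)$ of lines through $y=f_\be(x)$. By Lemma \ref{l.quadric}, the norm of $\Lambda_y$ on this family is a product of the norm of $W$ and a function $N$. Moreover, $N(x\wedge\cdot)$ is the norm of $E^\be$. Normalize $N$ to have maximum $1$ on the integral decomposable vectors. Since $x$ is general, $N(x\wedge u_2)=1$.

Let $\rho-1$ be the dimension of the sink of $E^\be$ in $E^\al$. Put $c=r-\rho+1\geq2$ and $U_m=\langle x,u_1,\ldots,u_{m-1}\rangle$. On $U_3$, the function $N$ comes from a lattice $U_3'$. The space $P_\be$ may be taken over any point of its sink. That sink avoids $x$, because $e$ vanishes on general fibers. As $U_3'/x$ is not proportional to $U_3/x$, the sink is a point $x'$ on the line $\langle x,u_1\rangle$.

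More generally, suppose that $m\leq c+1$ and that $N$ comes from a lattice $U'_m$. Then its sink is again $x'$. Indeed, $N(x\wedge u_2)=1$ shows that a sink containing $x$ would contain a hyperplane, which is false on $U_3$. So the sink projects isomorphically onto that of $U_m/x$, which is the point $u_1$.

\smallskip
\emph{Step 3.} Under the same assumption we show that $N$ comes from a lattice on $U_{m+1}$.

On a family of $\be$-lines through $x'$ we can write $e=L_\be\eta$ and $L_\be^2=L_\be\psi$, with $\eta$ and $\psi$ classes on the parameter space. Let $V\subset U_m$ be a $3$-space with sink $x'$. These spaces form a connected family mod $t$, so $\eta\neq0$ on the limit of $\Gr(2,V)$.

For $u\notin V$, the flags $v\in z\subset V+Ku$ with $v\in\PP(V)$ form a $\PP^2$-bundle over $\PP(V)$, birational to $\Gr(2,4)$. Consider its limit over a blow-up of the plane defined by $V\cap U'_m$, and let $h$ be the class of a line in that plane. This limit parametrizes lines through $x'$. The class $\eta$ vanishes on its fibers. Restricting to the subbundle $z\subset V$ gives $\eta=\lambda h(\psi-h)$ with $\lambda\neq0$. So $\eta^2\neq0$.

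Hence this fourfold maps birationally onto a component of the normalized limit of $\Gr(2,4)$, and $\eta$ descends to that component. Its $H^4$ thus has rank two. By (F3) the limit is a smooth quadric, so $N$ is standard on $V+Ku$.

The resulting norm of $u$ is $\max_vN(u\wedge v)/\|v\|$, where $v$ runs over any plane in $V$. So it is independent of $V$. Any two vectors of $U_{m+1}$ lie in some $V+Ku$. Therefore these norms define a lattice $U'_{m+1}$ inducing $N$. Every plane in $U_{m+1}$ meets $U_m$, so the whole limit of $\Gr(2,U_{m+1})$ lifts to lines through $x'$.

\smallskip
\emph{Step 4.} By induction we obtain a family $\PP(W)\times\Gr(2,m)$ of $\be$-lines through $x'$. Here $m=c+2$ if $\rho\geq2$, and $m=c+1=r+1$ if $\rho=1$. The class $\eta$ vanishes on the subfamily $\PP(W)\times\PP^{m-2}$ in a limit fiber. So it is a nonzero multiple of $\sigma_{1,1}$. Thus $e^j=L_\be\psi^{j-1}\eta^j$ is nonzero whenever
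\[j\leq m-2\quad\text{and}\quad3j\leq2m-4+\dim W .\]
As $x$ and $u_1$ vary, the points $x'$ sweep out a set of codimension at most $c$. So $j=\lfloor c/3\rfloor+1$ contradicts Lemma \ref{l.fat}, unless $r=c=3$ and $\dim W=1$. In that case the pair is $(D_n,\al_{n-3},\al_n)$. Lemma \ref{l.fat} and $e\neq0$ then give the subvariety $B$.

\subsubsection{The pairs $(B_n,\al_k,\al_n)$, $(F_4,\al_1,\al_3)$ and $(F_4,\al_1,\al_4)$}

Let $\al$ be the first root. We show that $\cY_\al$ is standard. The even-dimensional quadrics of $G/P_\al$ lift to $\al$-fibers, so we need only consider the odd-dimensional ones.

For $(F_4,\al_1,\al_4)$ these are the $\al$-fibers $Q^5$. A singular limit would contain a $\PP^3$. But $H^{\leq6}(F_4/P_{\al_4},\Z)$ is generated by $L_\be$, so Leray--Hirsch gives $L_\al^3\equiv0$ modulo $(2,L_\be)$. This is a contradiction.

In the other cases they have dimension $2r+1$. Each isotropic $\PP^{r-1}$ in such a quadric defines a conic, which is a $\be$-line $C$. The cone over this conic is the birational image of a $\PP^r$-bundle over $C$. Suppose that the limit quadric is singular. Diagonalize its equation, and choose $\PP^{r-1}$ by pairing off all coordinates except two with unit coefficients and one with a non-unit coefficient. The cone then degenerates to two copies of $\PP^{r+1}$. Only one component of the limit of the bundle dominates the limit of $C$. So one $\PP^{r+1}$ lifts to a fiber of $f_\be$, contradicting Lemma \ref{l.linear}.

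Thus $\cY_\al$ is standard. Suppose that $\cX$ is not, and apply Lemma \ref{l.compare} to $\be$.

\smallskip
For $(F_4,\al_1,\al_4)$ we have $(\rho_1,\rho_2)=(\frac12,\frac17)$. For $(B_n,\al_{n-2},\al_n)$ we have $(\rho_1,\rho_2)=(\frac2n,\frac2{n(n-1)})$. In the first case, and in the second for $n\geq4$, Lemma \ref{l.ratio} leaves at most $\cW=\g_{-1}$. This is not integrable.

For $(F_4,\al_1,\al_3)$ we have $(\rho_1,\rho_2)=(\frac23,\frac13)$. The four types of proper sinks in $C_3/P_{\al_2}$ give $\cK$ the graded ranks $(k_1,k_2)=(2,2)$, $(2,3)$, $(3,3)$ or $(4,3)$. In each case $\kappa\geq\frac32k_1+3k_2>2c$, a contradiction.

For $(B_n,\al_k,\al_n)$ with $n-k\geq3$, view $G/P_\be$ as $D_{n+1}/P_{\al_{n+1}}$. Its lines through $y$ form $\Gr(2,n+1)$. The quadrics given by the $4$-spaces containing a certain fixed vector $u_0$ lift to $\be$-fibers. By Lemma \ref{l.quadric} the norm is standard on each such $4$-space. Normalized at $u_0$, the resulting norms glue to a norm on $K^{n+1}$. So $\cY_\be$ is smooth over $\Delta$ by Proposition \ref{p.quadrics}, applied to $D_{n+1}$. This contradicts Lemma \ref{l.fat}(2).

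For $(B_3,\al_1,\al_3)$, Lemma \ref{l.proj}(3) gives $c=3$. So $\cK=T^\be$ and $f_\be(B)$ is a point. If the $\be$-fibers were standard, the cocharacter would be symplectic, and both of its extreme weights would be simple. The map $X\dashrightarrow S\to G/P_\be$ would then contract both kinds of fibers. It would be constant by (F2), although the image of $X$ in $S$ dominates $Q^5$. After exchanging the names of the roots, this gives (2). The proof of Proposition \ref{p.far} is complete.\qed

\subsection{Two adjacent roots}

We begin with an end node. The following lemma allows $|I|>2$.

\begin{lem}\label{l.end}
Let $\be\in I$ be an end node with neighbor $\al\in I$ and $\langle\be,\al^\vee\rangle=-1$. Suppose that the general fiber of $f_\be$ is $S^{I\setminus\{\be\}}$. Let $Z$ be the corresponding fiber of $\cY_{\{\al,\be\}}\to\cY_\be$. For general $z\in Z$, let $V^+\subset T_zZ$ be spanned by the sections of the relative tangent bundle along the $\be$-line through $z$. If $V^+\neq0$, then either $Z=\PP^r$ with $r$ even and $\dim V^+=1$, or $Z=\Gr(k,k+2)$ and $V^+=\C^k\otimes(\text{a line})$.
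\end{lem}

\begin{proof}
The variety $Z\subset\PP(V)$ is cominuscule for its automorphism group. The directions of the $\be$-lines give a linear map $V\to\Lambda_y$. Let $\mathfrak b$ be its base ideal on $Z\times\Delta$, and $B\subset Z$ the base scheme at $t=0$. By (F4), the exceptional divisors of the blow-up of $\mathfrak b$ give extra components. So their centers have even codimension in $Z$, by Lemma \ref{l.proj}.

By (F4) and generic smoothness, $V^+$ is the kernel of the differential of the linear projection at $z$. The relative tangent bundle has no positive summand on a general $\be$-line. By Lemma \ref{l.fat}(5), $V^+$ is therefore the top weight space of a cocharacter $\nu$ of the isotropy group. If $\be$ is long, this bundle is a limit of $\cO(-1)^{\dim Z}$. Then $\nu$ lies in the coroot lattice and has top weight $1$.

Let $Z_1\subset\PP(T_zZ)$ be the variety of lines. The cone over $Z_1$ meets $B$ in a scheme isomorphic to the homogeneous variety $H=Z_1\cap\PP(V^+)$. This cone is a general translate of a fixed one. By Kleiman's transversality theorem, $B$ is smooth along $H$, of codimension $c=\dim Z_1+1-\dim H$. Also, a general line $\Gamma\subset H$, if there is one, avoids any prescribed subset of codimension two in $B$. The normal bundle of $B$ has degree
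\[d=1+(K_H-K_{Z_1})\cdot\Gamma\]
on $\Gamma$. We claim that $c=2d$.

Locally $\mathfrak b=(y_1,\ldots,y_c)+t^m\mathfrak a$, where $\mathfrak a$ is an ideal on $B\times\Delta$ not divisible by $t$. It has no divisorial zeros on $B$, because $c+1$ is odd. So along $\Gamma$ the ideal $\mathfrak b$ is a complete intersection, and $t^m$ is a nowhere vanishing section of its conormal bundle. Consider the family of lines parametrized by the exceptional divisor over $\Gamma$. On its total space $L_\al^2=0$, $L_\be^{c+1}L_\al=1$ and $L_\be^{c+2}=c+1-d$. The class $q=L_\be(L_\be-L_\al)$ is a base class of $f_\al$, and
\[q^{c/2+1}=c/2-d.\]
By Lemma \ref{l.fat}(3), the fibers of $f_\al$ over $\Gamma$ exceed the general dimension $\varphi$ by at most $c$ generically, and by at most $c+1$ everywhere. So their union has dimension at most $\varphi+c+1$. By Lemma \ref{l.fat}(1), $q^{c/2+1}$ vanishes on it. This proves the claim.

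The possibilities for $\nu$ give the following table. There is no $\nu$ for $C_3/P_{\al_3}$, and $j\geq2$ for odd-dimensional quadrics. The case $V^+=T_zZ$ has $c=1$ and is omitted.
\[
\begin{array}{c|c|c|c}
Z&H&c&d\\\hline
\PP^r&\PP^{j-1}&r-j+1&c\\
\Gr(k,l)&\PP^{k-1}\times\PP^{j-1}&l-k-j+1&1\text{ and }c\\
Q^n,\ n\geq5&\PP^{j-1}&n-j&c-1\\
D_n/P_{\al_n},\ n=5,6,7&\PP^{n-3}&n&3\\
E_6/P_{\al_1}&\PP^3\text{ or }Q^6&8\text{ or }5&5\text{ or }3\\
E_7/P_{\al_7}&\PP^5&12&7
\end{array}
\]
We know that $c$ is even, and that $c=2d$ if $H$ contains a line. This leaves the two stated cases, and $(G,\be)=(E_7,\al_1)$ with $c=6$.

In the last case Lemma \ref{l.proj} gives a map $\PP^7\to X$ on which base classes of odd degree vanish. Let $E$ be the bundle of rank six of the factor $A_5$. Its class lies in $\Z[u]/(u^4)$, where $u=\cO(1)+\cO(-1)-2$. Write formally $E=\sum_{i=1}^3(2+v_i)$ with $v_i=\ell_i+\ell_i^{-1}-2$, and let $e_i$ be the elementary symmetric functions of the $v_i$. The decomposition
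\[56=2E+2(2+u)E+\Lambda^3E\]
reads $12(u+e_1)+2ue_1+2e_2+e_3=0$. So $e_1=-u+au^2+bu^3$ with $a,b\in\Z$. The Adams operations $\psi^2v=v^2+4v$ and $\psi^3v=v^3+6v^2+9v$ give
\[e_2=(1-6a)u^2-(5a+30b)u^3,\qquad e_3=(-1+26a+120b)u^3.\]
Comparing coefficients of $u^3$ yields $18a+72b=1$, which is impossible.
\end{proof}

\begin{prop}\label{p.near}
Let $I=\{\al,\be\}$ be adjacent, and suppose that $\cX$ is not standard. Then $(G,\al,\be)$ is, up to symmetry, $(A_{2m-1},\al_2,\al_1)$, $(D_n,\al_{n-2},\al_n)$ or $(B_3,\al_2,\al_3)$. In the first two cases $T^\al$ has a nonzero section on general $\be$-lines.
\end{prop}

\begin{proof}
Rank two is covered by \cite{WW17}. For a simple edge, $D^\al$ has slope $-1$ and no positive summand on general $\be$-lines. So it is balanced unless it has a section.

\smallskip
\emph{Case 1: $\be$ is a long end node and the edge is simple.} Apply Lemma \ref{l.end} and Corollary \ref{c.crit}(2).

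\smallskip
\emph{Case 2: $(C_n,\al_{n-1},\al_n)$, $(F_4,\al_3,\al_4)$, or $(B_n,\al_{n-1},\al_n)$ with $n\geq4$.} It suffices to exclude fat $\be$-fibers. Then $\cY_\al$ is smooth over $\Delta$, hence standard by Theorem \ref{t.HM}, and Lemma \ref{l.compare} applies with $T^\be$ of rank one.

So let $B$ and $\PP^{c+1}$ be as in Lemma \ref{l.proj}(2). In type $C$ the class $L_\be^2$ is divisible by $2$, so there is no plane. In the other two cases, restrict the representation of dimension $2n+1$ or $26$ to $\PP^{c+1}$. Its graded pieces of opposite degrees have the same class in $\Z[u]$. The middle piece is $u^2+4u$ plus a constant. So $u^2$ is divisible by $2$, which forces $c=2$.

By Lemma \ref{l.fat}, $[B]$ is the pullback of a nonzero primitive class in $H^4(G/P_\al)$. This group is spanned by $L_\al^2$ and the Schubert class $L_\be(L_\al-L_\be)$. The latter is not primitive and vanishes on $\al$-fibers. So $B$ meets the general $\al$-fiber $Z$ in codimension two. The linear projection in the proof of Lemma \ref{l.end} then has image of dimension at most one. This contradicts that lemma, since $Z$ is $Q^6$ or $\PP^r$ with $r\geq3$.

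\smallskip
\emph{Case 3: $(F_4,\al_2,\al_3)$.} Both kinds of fibers are planes. By Lemma \ref{l.proj}(3), no fat fiber meets a general one. By Lemma \ref{l.jump}(2), no surface as in that lemma passes through a general point. So by Corollary \ref{c.crit} we need only exclude the splitting $D^\al=\cO(-1)\oplus\cO(-3)$ on general $\be$-lines.

In that case the Grauert--M\"ulich theorem gives $\cO(-1)\subset D^\al$ on a general $\be$-fiber, hence a linear map $\C^3\to T_yY_\al$. If it is injective, the corresponding $\al$-lines contradict \eqref{e.even}. If not, they have the same image in $Y_\al$ along each line through the kernel. They then sweep out a surface of the kind just excluded.

\smallskip
\emph{Case 4: the edge is simple, neither root is an end node, and $G$ is not of type $C$.} We may assume that $S^\al=\PP(U)=\PP^k$ with $k\geq2$. By Lemmas \ref{l.proj} and \ref{l.jump}, $D^\be=\cO(-1)\otimes W$ with a lattice $W$ constant along $\PP(U)$. Suppose that $D^\al$ has a section on a general $\be$-line $C$. Then there is an extra component, so $S^\be$ is not a projective space.

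First let $S^\be=Q^3$, and let the extra component sweep out a set of codimension $c$. By (F5) and Lemma \ref{l.fat}, its general chains sweep out a projective space of dimension at least $c+2$, or a quadric of dimension $c+3\geq5$. Let $A$ be the tautological bundle of $G/P_\al$, and $\mathcal S$ the spinor bundle of rank two. The quadratic relation in $H^*(S)$ reads
\[c_2(A)\equiv L_\be^2-2c_2(\mathcal S)\pmod{L_\al}.\]
So the base class $c_2(A)$ is odd on planes. It therefore has a nonzero power of degree greater than $c$, contradicting Lemma \ref{l.fat}.

In the remaining cases every $\be$-line lies in a plane of its fiber. The line $C$ lies in a surface $\Sigma=\Gamma\times C$, where $\Gamma\subset\PP(U)$ is a line through a general point $x$. All $\be$-lines of $\Sigma$ have the same direction $w\in\PP(W)$. Indeed, $W$ descends to $Y_\be$, and $w$ is its top summand along the common image. So the lattice $U'$ defined by $\Lambda_y\cap(U\otimes w)$ differs from $U$. Let its sink have codimension $c$, and let $x'$ be a general point of it. By (F4) we may take $\Gamma=\langle x,x'\rangle$.

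The lines of $\PP(U')$ lying over $x'$ form a $\PP^c$, and they sweep out a $\PP^{c+1}$ in a fiber of $f_\al$. The lines of direction $w$ over a lift of $\Gamma$ sweep out a ruled surface. Its limit is the sum of $\Sigma$ and a plane in $\PP^{c+1}$. Since $C$ is general, $\Sigma$ meets no fat fiber of $f_\be$. By Lemma \ref{l.jump}(2), some base class $q$ of $f_\al$ of degree two is nonzero on $\Sigma$. It vanishes on the ruled surface, so it is nonzero on that plane.

Now replace $w$ by a line of directions through $w$. In the limit we obtain a bundle of planes through $x'$ over a blow-up of $\PP^c$. Let $h$ be the hyperplane class of $\PP^c$. The class $q$ vanishes on the planes and on the contracted section. So $q=\lambda hL_\be$ with $\lambda\neq0$, and the planes do not lie in $\PP^{c+1}$. Hence $q^j\neq0$ for $j=\lfloor c/2\rfloor+1$. This contradicts Lemma \ref{l.fat}.

\smallskip
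\emph{Case 5: $(C_n,\al_k,\al_{k+1})$ with $k\leq n-2$.} Here $S^\be=\PP(V)=\PP^r$, with $V$ symplectic. The $\al$-lines meeting this fiber have directions $a\otimes u\in A\otimes V$ at $y\in G/P_\al$. By Lemmas \ref{l.proj} and \ref{l.jump}, and by Lemma \ref{l.end} if $k=1$, neither relative tangent bundle has a section on the general lines of the other kind. It remains to show that the $\be$-fibers are standard.

For all primitive $a$ and $u$ we have $a\otimes u\neq0$ mod $t$. For $k=1$ this was just shown. For $k\geq2$, a base point would lower the degree of the main component of $\al$-lines and so produce an extra one. In particular, no fat fiber of $f_\be$ meets a general $\be$-fiber.

Each $a$ determines a linear space $\PP(M)\subset G/P_\al$ through $y$, with $M$ symplectic of rank $r+3$. The $\be$-fiber over $p\in\PP(M)$ is $\PP(p^\perp/p)$. By the previous paragraph, its lattice is induced by $M$ for $p$ near $y$. Let $\omega_0\neq0$ be the reduction of the form on $M$, and suppose that it is degenerate. Then $y\notin\ker\omega_0$, because the $\be$-fibers form a bundle near $y$.

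Let $\ell$ be a line from $y$ to $\ker\omega_0$, and $C$ the $\al$-line over it. The hyperplane $H=p^\perp$ is constant along $\ell$. So along $C$, the image of $T^\be$ in the tangent space of $Y_\be$ is generically spanned by
\begin{equation}\label{e.sympl}
\cO(-1)\otimes H/\ell=\cO(-1)^r .
\end{equation}
If $\omega_0$ has rank two, then $C$ can be taken general. But then $T^\be$ has degree $-r-1$ on $C$ and is saturated by (F4), a contradiction.

So $\omega_0$ has rank at least four. Put $\cD=A\otimes V$; then $T\PP(M)\subset\cD^2$. Apply \eqref{e.plane} to the $\al$-fibers and to the isotropic planes of $\PP(M)$, and then to $\PP(M)$ and $\cD^2$. This gives
\[[au,a'u]\in\cD,\qquad[au,av]\in\cD\ \text{ if }u\perp v,\qquad[[au,av],aw]\in\cD^2 .\]
Polarization and the Jacobi identity yield $\cD^2/\cD\cong S^2A$ and $\cD^3=\cD^2$. So $\cD^2=\cT$, and $A\otimes V$ injects into $T_yY_\al$. Hence the derivative of $T^\be$ along $C$ is injective, and \eqref{e.sympl} is saturated.

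Lift $\ell$ to an isotropic line over $K$. The $\PP^r$-bundle over it has $L_\be^{r+1}=r+1$. By \eqref{e.sympl}, the component of its limit that dominates $\ell$ has degree at least $r$. This component does not depend on the lift. If it were the whole limit, it would be the reduction of the lattice $p^\perp/p$. But that reduction is an elementary modification along a hyperplane of $H$ that varies with the lift. So for some lift there is a residual component of degree one. It is a pencil of spaces $\PP^r$ filling a $\PP^{r+1}$, contradicting Lemma \ref{l.linear}.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}

We need one more restriction on fat fibers. Let $I=\{\al,\be,\ga\}$, and let $g$ be the relative dimension of $G/P_{\{\al,\ga\}}\to G/P_\al$. Let $s_j$ be the push-forward of $L_\ga^{g+j}$ along this map. Modulo $L_\al$, it is a nonzero multiple of the characteristic class
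\[\xi\mapsto\int\langle\omega_\ga,\operatorname{Ad}(k)\xi\rangle^j\,dk\]
of the compact group of the diagram of $\{\be,\ga\}$. If the invariants of degree $j$ of that group are spanned by one polynomial $P$, this is a nonzero multiple of $P(\omega_\ga)P$.

\begin{lem}\label{l.triple}
Let $B\subset X$ have codimension $c$. Suppose that its general fiber $F$ under $f_{\{\al,\ga\}}$ has dimension $b+c$, where $b=\dim S^\be$.
\begin{enumerate}
\item We have $s_j\,m\,L_\be^b\cdot F=0$ for all $j\geq1$ and all base classes $m$ of $f_\al$.
\item Suppose that $\al,\ga$ are not $J$-connected, that $B$ meets a general $\al$-fiber in one point, and that $F$ is its intersection with a general $\{\al,\be\}$-fiber. Then $m\,L_\be^b\cdot F=0$ for all base classes $m$ of $f_\al$ of degree $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise a base class of $f_\al$ of degree $c$ is nonzero on $F$. By Lemma \ref{l.fat}, $f_\al(B)$ then has codimension exactly $2c$, and $B$ is a component of its preimage. So $B$ is a union of $\ga$-fibers. Moreover, the general fiber $F_1$ of $B\to Y_\al$ has dimension $b+g+c$, and its class is the pullback of some $z\in H_{2c}(G/P_\al)$.

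The image of $F_1$ in $Y_{\{\al,\ga\}}$ has dimension $g$. So $L_\ga^{g+j}F_1=0$, and hence $s_jz=0$. Since $L_\ga^gF_1$ is a positive multiple of $F$, this proves (1).

In (2), the composite $X\dashrightarrow B\to Y_\al$ is constant on general $\al$-fibers and $\be$-fibers. It is constant on $\ga$-fibers too, because the $\{\al,\ga\}$-fibers are products \cite{Li18a}. By (F2), $f_\al(B)$ is a point, so $\dim G/P_\al=2c$. But the image of a single $\{\al,\be\}$-fiber already has dimension $2c$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Theorem \ref{t.HM} and Propositions \ref{p.examples}, \ref{p.far} and \ref{p.near}, we may assume that $|I|\geq3$ and that $(G,I)$ is not in the list. By Corollary \ref{c.crit}(3), it suffices to exclude a $J$-connected pair $\{\al,\be\}$ with nonstandard fibers. We name its roots as in those propositions. In each argument we may pass to the fibers of a subset of $I$.

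\smallskip
\emph{Step 1: the pair has type $(B_3,\al_2,\al_3)$.} If $G=B_n$, put $\ga=\al_{n-3}$. The pair $\{\ga,\al\}$ has standard fibers, so $\ga$ and $\al$ define the same lattice for $\al_{n-2}$. Since $[D^\be,D^\ga]\subset D^\be+D^\ga$, this lattice is constant along $\be$-lines. So Corollary \ref{c.crit}(2) applies.

If $G=F_4$, then $I=\{\al_2,\al_3,\al_4\}$; put $\ga=\al_4$. On a space $\PP^{c+1}$ as in Lemma \ref{l.proj}(2), the class $s_2$ would be a nonzero multiple of $L_\be^2$. This contradicts Lemma \ref{l.triple}(1). So there are no fat $\be$-fibers, and $\cY_{\{\al,\ga\}}$ is a smooth Fano family. It is standard by Proposition \ref{p.far}. Hence $\cX$ is standard by Lemma \ref{l.compare}.

\smallskip
\emph{Step 2: the pair has type $(B_3,\al_3,\al_1)$.} If $G=F_4$, the pair $\{\al_3,\al_4\}$ has type $C_3$. So the $\al$-fibers are standard, contradicting Proposition \ref{p.far}. If $G=B_n$, put $\ga=\al_{n-3}$. Since $L_\be^5\cdot F>0$, the third Chern class of the tautological bundle of $G/P_\al$ contradicts Lemma \ref{l.triple}(2).

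\smallskip
\emph{Step 3: the pair has type $(D_n,\al_k,\al_n)$ with $c=n-k\geq3$.} Let $\delta$ be the unmarked spin node of its diagram.

Suppose first that $\delta$ has a marked neighbor $\ga$. The pair $\{\al,\ga\}$ has type $A$, so $\al$ and $\ga$ define the same lattice for $J_0$. Hence $\{\be,\ga\}$ has nonstandard fibers too. By Proposition \ref{p.far} this forces $c=4$, with $\al$ and $\ga$ attached to opposite ends of $J_0=A_3$. Both extreme weights of $E^\be$ relative to $E^\al$ are then simple. So $k=1$ for both pairs.

For the pair $\{\al,\be\}$, there are no fat $\al$-fibers, and all $\al$-fibers pass through the point $f_\al(B)$. The lines to this point give a subbundle $\cO\subset T^\al$ on a general $\be$-fiber $Q^6$. Likewise $\cO\subset T^\ga=(T^\al)^*(-1)$. So $c((T^\al)^*)/(1+h)$ has degree at most two. But its term of degree three is the difference of the two rulings of $Q^6$, a contradiction.

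So $\delta$ is an end node of $G$. Since $(G,I)$ is not in the list, $G$ has type $E$ and $\be$ has a marked neighbor $\ga$. By Lemma \ref{l.fat}(1) and $L_\be^{b+c}\cdot F>0$, the Segre class of degree $c$ of the $S^\be$-bundle is nonzero on $L_\be^b\cdot F$. In the following cases $s_c$ restricts to a nonzero multiple of that class, contradicting Lemma \ref{l.triple}(1):
\begin{itemize}
\item $c=3$: the diagram of $\{\be,\ga\}$ is $(A_{j+3},\al_j)$ with $j\leq3$, and the cubic invariant is nonzero at $\omega_j$;
\item $c=4$ and $\ga=\al_1$: the two classes are the Segre classes of the quadric bundles of an orthogonal bundle of rank eight and of its sum with $\cO^2$;
\item $c=5$: the diagram is $(E_6,\al_1)$, and the quintic invariant is nonzero both at $\omega_1$ and on $D_5$.
\end{itemize}
The remaining cases are $c=4$ with $\al=\al_1$, and $c=6$. In both, $k=1$. The Pontryagin classes of the $D_c$-bundle then vanish on $F$, so its Euler class does not. The adjoint representation of the group of $\{\be,\ga\}$ contains only one of the two half-spin representations of $D_c$. So its class $\ch_c$ contradicts Lemma \ref{l.triple}(2).

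\smallskip
\emph{Step 4: the pair has type $(A_{2m-1},\al_2,\al_1)$ or $(D_n,\al_{n-2},\al_n)$.} By Lemma \ref{l.jump} there is an extra component of $\be$-lines. If $\be$ has a second neighbor $\ga$, then $s_2$ gives a contradiction as in Step 1. So $\be$ is an end node of $G$.

Suppose that some unmarked node of the diagram of the pair has a marked neighbor other than $\al$. Replace $I$ by the set of $\al$, $\be$ and all such neighbors. The roots of $I\setminus\{\be\}$ are pairwise non-adjacent. By Steps 2 and 3 and Corollary \ref{c.crit}, the fibers of $f_\be$ are standard. So Lemma \ref{l.end} applies.

The space $V^+$ depends only on $z\in Z$, and it meets $T^\al_x$ for general $x$ over $z$. For $Z=\PP^r$ this is impossible, as $T^\al_x$ is a general proper subspace. For $Z=\Gr(k,k+2)$, let $\delta$ be the node acting on $\C^2$. It is unmarked, and by the choice of $I$ it is an end node of the original diagram. So the original $(G,I)$ is of type (2) in the list, a contradiction.

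Otherwise $\al$ is the branch node and has a second marked neighbor $\ga$. If $\{\al,\ga\}$ has standard fibers, the same argument applies to $\{\al,\be,\ga\}$. Here $\delta\neq\ga$, since otherwise $V^+$ would not meet a general $T^\al_x$. If $\{\al,\ga\}$ has nonstandard fibers, then $\ga$ is an end node too. So $G=D_{2m}$ and $I=\{\al,\be,\ga\}$.

In this last case, Lemma \ref{l.end} shows that the two pairs give subvarieties $B$ and $B'$ of codimension $c=2m-2$, each meeting a general $\al$-fiber $\PP^c$ in one point. They are swept out by spaces $\PP^{c+1}$ in $\be$-fibers and in $\ga$-fibers, respectively. If $B=B'$, the fibers of $f_\al$ along $B$ would have dimension at least $2c+2$, contradicting Lemma \ref{l.fat}. So $B\neq B'$.

A general $\{\al,\be\}$-fiber is a $\PP^c$-bundle over $\PP^{c+1}$, by (F3) and Lemma \ref{l.fat}(2), and $B$ is a section. Its general $\be$-lines project to the lines tangent to a non-integrable hyperplane distribution. Such a distribution is given by a skew form $\Omega$. By comparing degrees on these lines, it is a twist of the normal bundle of $B$. So it is locally free, and $\Omega$ is nondegenerate.

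On a general $\{\be,\ga\}$-fiber $\PP^1\times\PP^1$, the bundle $T^\al(1,1)$ is trivial for $t\neq0$. Let $\phi_\be$ and $\phi_\ga$ be the leading polar coefficients of its flat connection in the two directions. By flatness they commute. On general rulings the limit bundle is $\cO(1)\oplus\cO^{c-2}\oplus\cO(-1)$. So $\phi_\be$ and $\phi_\ga$ have rank one, and their images are the directions towards $B$ and $B'$. The kernel of $\phi_\be$ at $x$ is the $\Omega$-orthogonal of $x$. Since the images differ, $\phi_\be\phi_\ga=0$. Hence the point of $B'$ is $\Omega$-orthogonal to every general $x$ in its $\al$-fiber. This contradicts the nondegeneracy of $\Omega$.
\end{proof}

\end{document}
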